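\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title{Quadratic twists of central values for $\GL(n)$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a cuspidal automorphic representation of $\GL(n)$ over a global function field of odd characteristic, with central character of finite order, is determined up to contragredient by the central values of its quadratic twists, unless the root number forces them to vanish. The rank, the curve, the constant field and the ramification are arbitrary. This follows from a stronger statement: the twisted central values of any finite number of such representations, pairwise neither isomorphic nor contragredient, are algebraically independent functions of the quadratic character. In particular they are simultaneously nonzero infinitely often.
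\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the result}

The central value of an automorphic $L$-function governs periods, Fourier coefficients of metaplectic forms and Selmer groups. Twisting by quadratic characters produces a whole sequence of such values, and one may ask how much of the representation this sequence remembers. Luo and Ramakrishnan \cite{LR} showed that it determines a holomorphic newform, and Li \cite{Li} treated $\GL(2)$ over number fields. The next rank was reached in \cite{CD}.

\begin{thm}[Chinta--Diaconu]
Let $\pi$ and $\pi'$ be self-contragredient cuspidal automorphic representations of $\GL(3)$ over $\Q$ with trivial central character. If $L(\frac12,\pi\otimes\chi)=\kappa L(\frac12,\pi'\otimes\chi)$ for some $\kappa\neq0$ and all quadratic characters $\chi$, then $\pi\simeq\pi'$.
\end{thm}

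Kuan and Lesesvre \cite{KL} carried this over to number fields and gave a conditional result without self-duality. Hua and Huang \cite{HH} proved that a Hecke--Maass form for $\mathrm{SL}(3,\Z)$ is determined up to its dual.

These proofs evaluate a first moment over the quadratic family. Kuan and Lesesvre ask what happens for $n\geqslant4$, and explain why the method stops at $n=3$: the functional equations of the double Dirichlet series of \cite{BFH} no longer continue it to the point $(\frac12,1)$. The same series exist over function fields \cite{FF}, and their group of functional equations likewise becomes infinite for $n\geqslant4$. Geometry gives access to higher degrees when the size $q$ of the constant field tends to infinity \cite{Katz}, and to the moments of quadratic Dirichlet $L$-functions when $q$ is large in terms of the order of the moment \cite{BDPW,MPPRW}. For a fixed global field, we know of no earlier determination theorem by quadratic twists that covers all ranks.

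We answer the question in every rank over function fields. Let $F$ be a global function field of odd characteristic. For a finite set $S$ of places, let $X(S)$ be the group of Hecke characters $\chi$ of $F$ with $\chi^2=1$ and $\chi_v=1$ for $v\in S$. \emph{Throughout, cuspidal representations have central character of finite order, and $L$-functions are complete.} Call $\pi$ \emph{odd} if it is self-contragredient and $\varepsilon(\frac12,\pi)=-1$.

\begin{thm}\label{thm:det}
Let $\pi$ and $\pi'$ be cuspidal automorphic representations of $\GL(n)$ and $\GL(n')$ over $F$, with $\pi$ not odd, and let $S$ be a finite set of places. Suppose that for some $\kappa\neq0$ and all but finitely many $\chi\in X(S)$,
\begin{equation}\label{eq:prop}
L\left(\tfrac12,\pi\otimes\chi\right)=\kappa\cdot L\left(\tfrac12,\pi'\otimes\chi\right).
\end{equation}
Then $n=n'$, and $\pi'$ is isomorphic to $\pi$ or to its contragredient $\widetilde\pi$.
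\end{thm}

Three comments are in order. In the first two, $S$ contains the ramified places of $\pi$.
\begin{itemize}
\item[(i)] The contragredient cannot be excluded. If $\pi$ has trivial central character, then $\varepsilon(\frac12,\pi\otimes\chi)$ is constant on $X(S)$, so \eqref{eq:prop} holds for $\pi'=\widetilde\pi$.
\item[(ii)] The hypothesis on $\pi$ is necessary, since for odd $\pi$ all the central values in the family vanish. No non-vanishing has to be assumed. Other local conditions on $S$ are covered by first twisting $\pi$ and $\pi'$.
\item[(iii)] We prove nothing over number fields. The argument relies on the cohomological formula for $L$-functions, whose counterpart there is the equivariant Tamagawa number conjecture.
\end{itemize}

\subsection{Independence and non-vanishing}

Proportionality is the simplest relation that twisted central values could satisfy. We rule out all the others as well.

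\begin{thm}\label{thm:ind}
Let $\pi_1,\dots,\pi_\ell$ be cuspidal automorphic representations of $\GL(n_1),\dots,\GL(n_\ell)$ over $F$. Suppose that none is odd, and that $\pi_i\not\simeq\pi_j,\widetilde\pi_j$ for $i\neq j$. Then for every finite set $S$ of places, the points
\[
\left(L(\tfrac12,\pi_1\otimes\chi),\dots,L(\tfrac12,\pi_\ell\otimes\chi)\right),\qquad\chi\in X(S),
\]
are Zariski dense in $\C^\ell$.
\end{thm}

\begin{thm}\label{thm:nv}
Let $\pi_1,\dots,\pi_\ell$ be cuspidal automorphic representations over $F$, of any ranks, none of them odd. For every finite $S$ there are infinitely many $\chi\in X(S)$ such that $L(\frac12,\pi_i\otimes\chi)\neq0$ for all $i$.
\end{thm}

We obtain no density of such characters. For the trivial representation of $\GL(1)$, the density question is Chowla's conjecture over function fields, for which see the recent work of Koymans, Pagano and Shusterman \cite{KPS} and the preprint \cite{Ch}.

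\subsection{Outlook of the proof}

We compute no moment, and argue $2$-adically. Take a group $\W$ of $2^r$ quadratic characters. The aim is to find one more character $\chi$ for which the $2^r$ values $L(\frac12,\pi\otimes\chi\omega)$, $\omega\in\W$, can be varied almost independently.

Section \ref{sec:back} collects the duality theory we need. Sections \ref{sec:mod2} and \ref{sec:lift} contain the main construction: a quadratic twist that carries cohomology classes modulo $2^N$, with coefficients in a group ring, whose local components are prescribed. Modulo $2$ this is done with blocks of six places. To pass from $2^d$ to $2^{d+1}$, we prepare one auxiliary character for each error that could occur, solve the problem modulo $2^d$ over the field they generate, and then pick the character that cancels the actual error. No hypothesis on residual representations is needed.

In Section \ref{sec:det} these classes give an approximate formula of the shape
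\[
L\left(\tfrac12,\pi\otimes\chi\omega\right)\approx\Delta(\omega)\cdot\det b(\omega)^2\cdot\det\big(h(\omega)Y(\omega)-X(\omega)\big).
\]
We choose the matrices $h(\omega)$ and $b(\omega)$ freely for each $\omega$. We have no control over $\Delta$, $X$ and $Y$, but to any fixed precision they are described by $r^{O(1)}$ bits. A polynomial relation would impose $2^r$ conditions, and Section \ref{sec:proof} concludes by counting.

Several ideas come from earlier work. Modifying Selmer groups by twisting at well-chosen places is the method of Mazur and Rubin \cite{MR}. The use of congruences across a cube of twists to reach higher powers of $2$ is due to Smith \cite{Smith}, and Morgan \cite{Morgan} prescribes the first Cassels--Tate pairing of a twist. Cancelling the self-interaction of a place against that of similar places is a device from the theory of solvable Galois groups of Scholz, Reichardt and Shafarevich \cite[Chapter IX]{NSW}. Kriz and Nordentoft \cite{KN} use the group ring interpolation of twisted central values to prove non-vanishing.

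\section{Background}\label{sec:back}

\subsection{Galois representations}

Let $G$ be the absolute Galois group of $F$, let $G_\Sigma$ be its largest quotient unramified outside $\Sigma$, and let $\nu:G\to\Z_2^\times$ be the cyclotomic character. Fix a generator of $\Z_2(1)$ and an isomorphism $\C\simeq\overline{\Q}_2$. Absolute values are $2$-adic. Each place $v$ comes with a decomposition group, an element $\tau_v$ generating tame inertia, and a Frobenius element $\varphi_v$. These may be chosen when $v$ is introduced. A character or a class is \emph{trivial at $v$} if its restriction to the decomposition group is trivial. We write $M^\vee$ for the dual of $M$ twisted by $\nu$.

Let $\pi$ be cuspidal on $\GL(n)$. By Lafforgue \cite{Laf}, $\pi$ is tempered at every place, and there is an absolutely irreducible representation $V$ of $G$, of dimension $n$ over a finite extension of $\Q_2$, such that
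\[
L_v(s+\tfrac12,\pi\otimes\chi)=L_v(s,V^\vee\otimes\chi)
\]
for all $v$ and all quadratic $\chi$, and likewise for $\varepsilon$-factors. The representation $V$ determines $\pi$, and $V^\vee$ corresponds to $\widetilde\pi$. Tempered local factors have no pole at $\frac12$, so local duality and the Euler characteristic formula give
\begin{equation}\label{eq:local}
H^i(F_v,V\otimes\chi)=0\qquad\text{for all }i,\ v,\ \chi.
\end{equation}
If $V\simeq V^\vee$, we call $V$ orthogonal or symplectic according as the resulting form is symmetric or alternating.

We use Poitou--Tate duality \cite[Chapter VIII]{NSW} in the following form. Let $M$ be a finite $G$-module of $2$-power order, and let $\mathcal L_v\subset H^1(F_v,M)$ be subgroups, almost all equal to the unramified one. An element $(e_v)$ of $\bigoplus_vH^1(F_v,M)/\mathcal L_v$ comes from $H^1(F,M)$ if and only if $\sum_v\inv_v(e_v\cup y)=0$ for every $y\in H^1(F,M^\vee)$ with $y_v\in\mathcal L_v^\perp$ for all $v$.

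\subsection{Coefficients in a group ring}

Let $d\geqslant1$ and let $K/F$ be a finite Galois extension with group $\Gamma$, containing $\mu_{2^{d+1}}$. Put $\Lambda_d=(\Z/2^d)[\Gamma]$, with $G$ acting on the left and with the involution $g^*=\nu(g)g^{-1}$. For a matrix, $t^*$ is the conjugate transpose. A square matrix, or an element of the ring, is \emph{Hermitian} if $t=t^*$ and \emph{even} if it has the form $t+t^*$. The same notation applies to $\Z_2[G]$.

By Shapiro's lemma $H^1(F,\Lambda_1)=H^1(K,\F_2)$. We view quadratic characters of $G$ as elements of this group by restriction. If $K\subset K'$, the projection $\pr:\Lambda'_d\to\Lambda_d$ induces corestriction.

Let $M$ be a finite $\Lambda_d$-module, $\vartheta$ a quadratic character, and $p$ a place split in $K$.
\begin{itemize}
\item If $\vartheta$ is trivial at $p$, or if $d=1$, a class $y\in H^1(F_p,M\otimes\vartheta)$ amounts to an arbitrary pair
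\[
\xi_p(y)=y(\varphi_p)\in M,\qquad\eta_p(y)=y(\tau_p)\in M.
\]
For a set $P$ of such places, $\xi_P$ and $\eta_P$ denote the corresponding column vectors.
\item If $\vartheta$ is ramified at $p$, take $\varphi_p\in\ker\vartheta$. By the relation $\varphi_p\tau_p\varphi_p^{-1}=\tau_p^{\mathrm Np}$, the local cohomology is computed by
\begin{equation}\label{eq:tame}
M\xrightarrow{\ (0,-2)\ }M\oplus M\xrightarrow{\ (2,0)\ }M,
\end{equation}
where the middle coordinates are the values at $\varphi_p$ and $\tau_p$. We call a class \emph{Scholz at $p$} if it vanishes on $\varphi_p$.
\end{itemize}
Scholz classes are inflated from a group of order $2$. The cup product of two of them, for $M$ and $M^\vee$, is zero, because $H^2(\Z/2,\mu_{2^d})$ dies in $H^2(\Z/2,\mu_{2^{d+1}})$. By counting, the Scholz condition is self-dual.

For $a\in H^1(F_v,\Lambda_d\otimes\vartheta)$ and an element $x$ of a $\Lambda_d$-module, let $ax$ be the image of $a$ under $\lambda\mapsto\lambda x$. For $y\in H^1(F_v,M\otimes\vartheta)$, define $\pair ay_v\in M$ by
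\[
x(\pair ay_v)=\inv_v(ax\cup y)\qquad(x\in M^\vee).
\]
This pairing is natural in $M$, and it commutes with $\pr$ and with reduction of $d$. For $M=\Lambda_d$ we have $\pair ya_v=-\pair ay_v^*$. It vanishes if both classes are unramified or both are Scholz. It also vanishes if $y$ is a global class that dies over $K$, since $ax$ is a corestriction. In the first case above, with $\tau_p$ suitably normalized,
\[
\pair ay_p=\xi_p(a)^*\eta_p(y)-\eta_p(a)^*\xi_p(y).
\]
For global classes $\sum_v\pair ay_v=0$, which we call \emph{reciprocity}.

\begin{lem}\label{lem:even}
There is a finite Galois extension $\widetilde K/F$ containing $K$ such that, for every finite Galois $K'\supset\widetilde K$, the projection to $\Lambda_1$ of a Hermitian matrix over $\Lambda_1'$ is an even matrix plus a diagonal matrix over $\F_2$. Finitely many given places that are split (resp.\ unramified) in $K$ can be kept split (resp.\ unramified) in $\widetilde K$.
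\end{lem}

\begin{proof}
Let $g\in\Gamma$ have order $2$, and write $K=K^g(\sqrt a)$. Either $-1$ is a square in $K^g$ or we may take $a=-1$. In both cases the symbol $(a,-1)$ is trivial, so the character of $K/K^g$ is the square of a character of order $4$. By weak approximation we may multiply the latter by a quadratic character to make it trivial, resp.\ unramified, above the given places. Let $\widetilde K$ be the Galois closure of the compositum of these quartic extensions, for all $g$. Then every element of order $2$ of $\mathrm{Gal}(K'/F)$ maps to $1$ in $\Gamma$. A Hermitian element of $\Lambda_1'$ is a sum of terms $g+g^{-1}$ and of group elements with square $1$, and the lemma follows.
\end{proof}

\section{Twists modulo two}\label{sec:mod2}

\subsection{Neutral characters}

Fix a quadratic character $\theta$, a place $v_0$ where it ramifies, and a finite set $P$ of places. From now on all fields $K$ are finite Galois over $F$, contain $\mu_4$ and are unramified at $v_0$. We write $K(\theta)$ for the compositum of $K$ and the field cut out by $\theta$. A \emph{probe} is a place split in $K(\theta)$. A \emph{level} is a pair $(K,\Sigma)$ such that $P$ consists of probes and $\Sigma$ is a finite set containing $P$ and the places ramified in $K(\theta)$.

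Let $\chi\in X(\Sigma)$, and suppose that its set $D$ of ramified places is split in $K$. For a finite $\Lambda_1$-module $M$ put
\[
\mathcal Y_\Sigma(M,\chi)=\{y\in H^1(G_{\Sigma\cup D},M):\ \xi_P(y)=0,\ y\text{ is Scholz on }D\},
\]
where the Scholz condition refers to $\theta\chi$. We say that $\chi$ is \emph{neutral} for $(K,\Sigma)$ if for every $M$ there is an isomorphism $\mathcal Y_\Sigma(M,1)\simeq\mathcal Y_\Sigma(M,\chi)$ commuting with localization on $\Sigma\setminus P$.

\begin{lem}\label{lem:trans}
Let $\chi_1$ be neutral for $(K,\Sigma)$, with ramified set $D_1$. Let $\chi_2$ be neutral for $(K',\Sigma')$, where $K'\supset K(\chi_1)$ and $\Sigma'\supset\Sigma\cup D_1$. Then $\chi_1\chi_2$ is neutral for $(K,\Sigma)$.
\end{lem}

\begin{proof}
Each character is trivial where the other ramifies. Hence the subgroups $\mathcal Y_\Sigma(M,\chi_1\chi_2)\subset\mathcal Y_{\Sigma'}(M,\chi_2)$ and $\mathcal Y_\Sigma(M,\chi_1)\subset\mathcal Y_{\Sigma'}(M,1)$ are cut out by the same local conditions on $\Sigma'\setminus\Sigma$.
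\end{proof}

\subsection{Auxiliary places}

The set $P$ plays no role in this subsection. Let $\zeta\in H^1(F_{v_0},\Lambda_1)$ be the unramified class with $\varphi_{v_0}\mapsto1$. A \emph{datum} is a family $z=(z_v)_{v\in\Sigma}$ of classes in $H^1(F_v,\Lambda_1)$ with $z_{v_0}\in\{0,\zeta\}$, in which every other nonzero component is of one of the following kinds:
\begin{itemize}
\item an unramified class at a place unramified in $K(\theta)$;
\item a class at a probe with $\xi=0$, or with $\xi=1$ and $\eta$ even.
\end{itemize}

\begin{lem}\label{lem:one}
For each datum $z$ there are infinitely many places $p\notin\Sigma$, split in $K$, that carry a class $\alpha_p\in H^1(G_{\Sigma\cup\{p\}},\Lambda_1)$ with localization $z$ on $\Sigma$, with $\alpha_p(\tau_p)=1$, and with $\alpha_p(\varphi_p)$ equal to an even element plus an element of $\F_2$. Moreover $\theta(\varphi_p)=-1$ if and only if $z_{v_0}=\zeta$, and
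\begin{equation}\label{eq:frob}
y(\varphi_p)=\sum_{v\in\Sigma}\pair{z_v}y_v\qquad\text{for every $\Lambda_1$-module $M$ and every }y\in H^1(G_\Sigma,M).
\end{equation}
\end{lem}

\begin{proof}
Pairing with $z$ is a linear form on $H^1(G_\Sigma,\Lambda_1)$. It is therefore an element of the Galois group of the largest elementary abelian $2$-extension of $K$ unramified outside $\Sigma$. By Chebotarev's theorem, choose $p$ such that $\varphi_p$ is this element. Poitou--Tate duality then gives $\alpha_p$.

To get the property of $\alpha_p(\varphi_p)$, carry this out over the field $\widetilde K$ of Lemma \ref{lem:even} and project. Indeed, $z$ lifts to a datum $\tilde z$ over $\widetilde K$, zero at the new ramified places, and $\pair{\tilde z_v}{\tilde z_v}_v=0$ for all $v$. So $\tilde\alpha_p(\varphi_p)$ is Hermitian by reciprocity.

The last two assertions are reciprocity for $\alpha_p$ against $\theta$ and against $y$.
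\end{proof}

We call $(\alpha_{p'}(\varphi_p))_{p,p'}$ the \emph{linking matrix} of a set of such places, and its diagonal entries the \emph{self-linkings}. It is Hermitian when the data are orthogonal to each other. When a new place is chosen, its linking with all earlier ones can be prescribed, by adding them to $\Sigma$. Its self-linking cannot be prescribed, and the next lemma gets around this.

\begin{lem}\label{lem:twins}
Let $z_1,\dots,z_a$ be data supported on $v_0$ and on probes, with $\xi=0$ at the probes. To each possible list $s=(s_1,\dots,s_a)$ of self-linkings attach a Hermitian matrix $H(s)$ of size $2a$, whose $i$-th diagonal $2\times2$ block depends only on $s_i$. Then, outside any given finite set, there are $a$ pairs of places as in Lemma \ref{lem:one} with the following properties. Both places of the $i$-th pair have datum $z_i$ and the same self-linking $s_i$, and the linking matrix agrees with $H(s)$ off the diagonal.
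\end{lem}

\begin{proof}
A \emph{run} of type $i$ is a sequence of $|\Lambda_1|+1$ places with datum $z_i$, in which each place is linked to each earlier one as the $i$-th block requires for the self-linking of that earlier place. Two places of a run have the same self-linking, so each run supplies a candidate for the $i$-th pair.

Make $N_1$ runs of type $1$, then $N_2$ runs of type $2$, and so on, with $N_1\gg N_2\gg\dots\gg N_a=1$. When the runs of type $i$ are complete, at least $N_i/|\Lambda_1|$ of their candidates share one self-linking $s_i$. As $N_i$ is large, we can distribute among these candidates all possible systems of linkings with the places still to be chosen. We impose those linkings when the later places are chosen.

At the end $s$ is known. Select the pairs of types $a,a-1,\dots,1$ in this order, each with the required linkings to those already selected.
\end{proof}

\subsection{Blocks of six places}

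\begin{prop}\label{prop:six}
Let $(K,\Sigma)$ be a level. Let $z,z'$ be column vectors over $\Lambda_1$ indexed by the probes in $\Sigma$, with $z$ supported on $P$. There is a neutral character $\chi$, ramified at a set $D=\{p_1,\dots,p_6\}$ avoiding any given finite set, with the following properties.
\begin{itemize}
\item[(i)] For every $M$ and $y\in H^1(G_\Sigma,M)$ there is a class in $H^1(G_{\Sigma\cup D},M)$, Scholz on $D$, with the same localizations on $\Sigma$ as $y$, except that at the probes $\eta$ is replaced by $\eta+(zz'^*+z'z^*)\xi$.
\item[(ii)] If $z=z'=0$, there are classes $\alpha_j\in H^1(G_{\Sigma\cup\{p_j\}},\Lambda_1)$ with $\alpha_j(\tau_{p_j})=1$, equal to $\zeta$ at $v_0$ and trivial on the rest of $\Sigma$, such that $\chi$ is the augmentation of $\sum\alpha_j$. Whenever $a_1,\dots,a_6\in M$ have sum zero, some combination $\sum\alpha_jx_j$ is trivial on $\Sigma$ and takes the value $a_j$ at each $\varphi_{p_j}$.
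\end{itemize}
\end{prop}

\begin{proof}
Let $\mathcal H$ be the free right $\Lambda_1$-module of rank $6$ with the Hermitian form $(\ ,\ )$ given by three orthogonal hyperbolic pairs $f,f'$; $v,v'$; $w,w'$. Given self-linkings $s_1,s_2,s_3$, write $s_i\in t_i+t_i^*+\F_2$ and put
\begin{align*}
b_1&=f+f't_1,&b_3&=f+f't_2+v,&b_5&=f+f't_3+v',\\
b_2&=b_1+f'+w,&b_4&=b_3+w',&b_6&=b_5+w+w'.
\end{align*}
Then $\sum b_j=f'$, and it follows that the $b_j$ form a basis. Every row of their Gram matrix has sum $(b_i,f')=1$, and the diagonal entries are the $t_i+t_i^*$.

View $z,z'$ as data with $\xi=0$ and $\eta=z,z'$. Apply Lemma \ref{lem:twins} to this Gram matrix and to the data $\zeta$, $\zeta+z$, $\zeta+z'$. Let $\chi$ be the quadratic character obtained from $\sum\alpha_j$ by augmentation. It ramifies exactly on $D$, and it is trivial on $\Sigma$ because each datum occurs twice.

Multiply $\varphi_{p_i}$ by $\tau_{p_i}$ if necessary, so that $\theta\chi(\varphi_{p_i})=1$. The linking matrix still differs from the Gram matrix only by a diagonal matrix over $\F_2$. Since $\theta(\varphi_{p_i})=-1$, we have $\chi(\varphi_{p_i})=-1$, so each row sum of the linking matrix has augmentation $1$. Hence the two matrices are equal.

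For $x=\sum b_jx_j\in\mathcal H\otimes M$ put $\alpha(x)=\sum\alpha_jx_j$. Its value at $\varphi_{p_i}$ is $(b_i,x)$. Its localization on $\Sigma$ is
\begin{equation}\label{eq:cl}
\zeta\,(f',x)+z\,(v',x)+z'\,(v,x),
\end{equation}
as one checks on the basis. This gives (ii), because $(f',x)=\sum_j(b_j,x)$.

Every class in $H^1(G_{\Sigma\cup D},M)$ is uniquely of the form $y+\alpha(x)$ with $y\in H^1(G_\Sigma,M)$. By \eqref{eq:frob}, it is Scholz on $D$ exactly when
\[
x=f'\pair\zeta y_{v_0}+v'z^*\xi(y)+vz'^*\xi(y).
\]
For this $x$, the expression \eqref{eq:cl} equals $(zz'^*+z'z^*)\xi(y)$, which proves (i). If $\xi_P(y)=0$, then $z^*\xi(y)=0$ and only $\eta_P$ changes. So $\chi$ is neutral.
\end{proof}

We call the characters with $z=z'=0$ \emph{plain}.

\section{Lifting process}\label{sec:lift}

We now prescribe classes modulo any power of $2$. The prescription is exact apart from one bit for each place of $P$, and the target may depend on these bits.

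\begin{prop}\label{prop:lift}
Let $d\geqslant1$, let $(K,\Sigma)$ be a level with $\mu_{2^{d+1}}\subset K$, and let $R\subset\Sigma\setminus P$ be a set of probes. For $m\in\{0,1\}^P$ let $t(m)$ and $u(m)$ be matrices over $\Lambda_d$ of sizes $P\times P$ and $R\times P$. Suppose that $t(m)\bmod2$ and $u(m)\bmod4$ do not depend on $m$, and put
\[
H(m)=t(m)+t(m)^*+2\,\diag(m).
\]
Then there exist $m$, a neutral character $\chi$ with ramified set $D$, and a row $c=(c_p)_{p\in P}$ of classes in $H^1(G_{\Sigma\cup D},\Lambda_d\otimes\theta\chi)$, Scholz on $D$ and trivial on $\Sigma\setminus(P\cup R)$, such that
\begin{equation}\label{eq:data}
\xi_P(c)=1,\qquad\eta_P(c)=H(m),\qquad\xi_R(c)=0,\qquad\eta_R(c)=u(m).
\end{equation}
\end{prop}

\begin{proof}
We argue by induction on $d$, for all levels at once.

Let $d=1$, so that nothing depends on $m$. Lemma \ref{lem:one} gives classes $c_p$ with the required localizations on $\Sigma$, each ramified at one further place. These places form a set $P'$ of probes, and $\eta_{P'}(c)=1$. The matrix $\xi_{P'}(c)$ is Hermitian by reciprocity. After adjusting the Frobenius elements at $P'$ it is even, say $t_0+t_0^*$.

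Let $Z$ be the square matrix on $P\cup P'$ whose rows in $P$ are $(t_0\ \ 1)$ and whose other rows are zero. Apply Proposition \ref{prop:six}(i) once for each $p\in P$, with $z$ the basis vector at $p$ and $z'^*$ the row of $Z$ at $p$, enlarging the level each time as in Lemma \ref{lem:trans}. In total this adds $(Z+Z^*)\xi$ to $\eta$. So $\eta_P$ changes by $2(t_0+t_0^*)=0$, and $\eta_{P'}$ becomes $0$. This settles $d=1$.

Now assume the result for $d$, and take a problem modulo $2^{d+1}$.

\medskip\noindent\emph{Step 1: preparing the corrections.}
By Chebotarev's theorem, choose a finite set $R'$ of probes outside $\Sigma$ such that only $0$ and $\theta$ in $H^1(G_\Sigma,\Lambda_1)$ are trivial on $R'$. Put $\Sigma_1=\Sigma\cup R'$.

Let $\delta$ run over triples $(t_\delta,m_\delta,u_\delta)$. Here $t_\delta$ and $u_\delta$ run over representatives modulo $2$ of the matrices over $\Lambda_{d+1}$ of sizes $P\times P$ and $R'\times P$. The matrix $m_\delta$ is diagonal with entries $0$ or $1$, and we require $m_\delta=0$ if $d=1$. For each $\delta$ take a plain character $\chi_\delta$ for $(K,\Sigma_1)$, with classes $\alpha_{\delta,j}$, so that the ramified sets $D_\delta$ are disjoint.

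Let $K'$ be a field that contains the field $\widetilde K$ of Lemma \ref{lem:even} and over which all the $\alpha_{\delta,j}$ die. We can take it unramified at $v_0$ and split on $P\cup R\cup R'$. Let $\Sigma'$ consist of $\Sigma_1$ and the places ramified in $K'$. The ring homomorphisms
\[
\pr_\delta:\Lambda'_{d+1}\to\Lambda_{d+1},\qquad g\mapsto\chi_\delta(g)\,\pr(g),
\]
commute with $*$ and are congruent to $\pr$ modulo $2$. They are $G$-maps into $\Lambda_{d+1}\otimes\chi_\delta$.

Let $w_\delta\in\mathrm{Gal}(K'/K)$ be the image of $\tau_p$ for some $p\in D_\delta$. Then $\chi_{\delta'}(w_\delta)=-1$ exactly when $\delta'=\delta$. In particular each element of $\Gamma$ has a lift on which all the $\chi_\delta$ are trivial. We use these lifts to regard matrices over $\Lambda_{d+1}$ as matrices over $\Lambda'_{d+1}$. Put
\[
t'(m)=t(m)+\sum_\delta(1-w_\delta)(2^{d-1}t_\delta+2^{d-2}m_\delta),
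\]
and let $u'(m)$ be $u(m)$ on $R$ and $\sum_\delta(1-w_\delta)2^{d-1}u_\delta$ on $R'$. Let $H'(m)$ be formed from $t'(m)$. Then $\pr\,H'(m)=H(m)$, and $\pr\,u'(m)$ vanishes on $R'$. On the other hand
\begin{equation}\label{eq:signal}
\pr_\delta H'(m)=H(m)+2^d(t_\delta+t_\delta^*+m_\delta),\qquad\pr_\delta u'(m)=2^du_\delta\ \text{ on }R'.
\end{equation}
On $R$, all these projections of $u'(m)$ equal $u(m)$.

Apply the induction hypothesis at the level $(K',\Sigma')$ to $t'$ and $u'$ modulo $2^d$. We obtain $m$, $\chi$, $D$ and a row $c'$. If $d=1$ we may take $m=0$.

\medskip\noindent\emph{Step 2: lifting with errors.}
Write $\iota$ for multiplication by $2^d$, from coefficients modulo $2$ to coefficients modulo $2^{d+1}$. The classes $c'$ lift modulo $2^{d+1}$ everywhere locally. The global obstruction lies in the Brauer group of $K'$, so they lift to a row $\tilde c$.

By weak approximation in $K'^\times/K'^{\times2}$, we may assume that $\tilde c$ is Scholz on $D$ and has exactly the prescribed localizations on $\Sigma'$ modulo $2^{d+1}$. At every other place, $\tilde c$ is an unramified class plus $\iota e'_v$, where $e'_v$ is a row in $H^1(F_v,\Lambda'_1)$ that is zero for almost all $v$. Put $e_v=\pr\,e'_v$, and $e_v=e'_v=0$ on $\Sigma'\cup D$. Note that $\pr_\delta e'_v=e_v$ for every $\delta$.

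\medskip\noindent\emph{Step 3: moving the errors to the probes.}
We claim that there is a row $\psi$ in $H^1(F,\Lambda_1)$ that is trivial on $\Sigma\setminus P$, is Scholz on $D$, has $\xi_P(\psi)=0$, and is such that $\psi_v+e_v$ is unramified for $v\notin\Sigma_1\cup D$.

The classes to be tested in Poitou--Tate duality are those of $\mathcal Y_{\Sigma_1}(\Lambda_1,\chi)$ that are trivial on $R'$. By neutrality and the choice of $R'$, there are at most two of them, so they are $0$ and $\theta\chi$. The class $\theta\chi$ is the reduction of the cocycle
\[
g\longmapsto\tfrac12(\theta\chi(g)-1)\sum_{\gamma\in\Gamma}\gamma\ \in\ \Lambda_{d+1}\otimes\theta\chi,
\]
which is Scholz on $D$, trivial on $P\cup R\cup R'$ and unramified outside $\Sigma\cup D$. Reciprocity for this cocycle and $\pr\,\tilde c$ gives $\sum_v\pair{\theta\chi}{e_v}_v=0$. This proves the claim.

\medskip\noindent\emph{Step 4: the shape of the error.}
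Let $\bar c=c'\bmod2$ and $E=\sum_v\pair{\bar c}{e'_v}_v$, a $P\times P$ matrix over $\Lambda_1'$. Apply reciprocity to $\tilde c$ and itself. The places of $\Sigma'$ contribute $H'(m)-H'(m)^*=0$, and those of $D$ contribute zero. The others contribute $\iota(E+E^*)$. So $E$ is Hermitian.

Next, reciprocity for $\pr\,\bar c$ and $\psi$ gives $\eta_P(\psi)=\pr\,E$, because at each place of $\Sigma'\setminus P$ one of the two is trivial. By Lemma \ref{lem:even},
\[
\eta_P(\psi)=t_1+t_1^*+\diag(m_1)\qquad\text{for some }t_1\text{ and some }m_1\in\{0,1\}^P.
\]

\medskip\noindent\emph{Step 5: choosing the correction.}
Consider the row $c_\delta=\pr_\delta\tilde c+\iota\psi$, with coefficients in $\Lambda_{d+1}\otimes\theta\chi\chi_\delta$. It is unramified outside $\Sigma_1\cup D$, Scholz on $D$, and as required on $\Sigma\setminus P$. It has $\xi_P=1$.

Choose $u_\delta\equiv\eta_{R'}(\psi)$. By \eqref{eq:signal}, $c_\delta$ is then unramified on $R'$. If $d\geqslant2$, choose $t_\delta\equiv t_1$ and $m_\delta=\diag(m_1)$, which gives $\eta_P(c_\delta)=H(m)$. If $d=1$, choose $t_\delta\equiv t_1+\frac12(t(m_1)-t(0))$, which gives $\eta_P(c_\delta)=H(m_1)$, and replace $m$ by $m_1$. This does not change $u(m)$ modulo $4$. In both cases \eqref{eq:data} holds.

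\medskip\noindent\emph{Step 6: the places of $D_\delta$.}
On $D_\delta=\{p_1,\dots,p_6\}$ we have $c_\delta=\iota\psi$, with $\psi$ unramified. Apply reciprocity to $\beta=\sum_j\alpha_{\delta,j}$ and $\psi$. The class $\beta$ is trivial on $\Sigma_1$. Since it dies over $K'$, it is trivial on $D$ and pairs to zero with every $e_v=\pr\,e_v'$. Only $D_\delta$ remains, so $\sum_j\psi(\varphi_{p_j})=0$.

Proposition \ref{prop:six}(ii) now gives a row $\psi'$ of combinations of the $\alpha_{\delta,j}$ that is trivial on $\Sigma_1$ and agrees with $\psi$ at each $\varphi_{p_j}$. It is trivial on $D$ as well. Hence $c_\delta+\iota\psi'$ is Scholz on $D\cup D_\delta$ and keeps all the other required properties. Finally, $\chi_\delta\chi$ is neutral for $(K,\Sigma)$ by Lemma \ref{lem:trans}.
\end{proof}

\section{A determinant formula}\label{sec:det}

Let $\pi_1,\dots,\pi_\ell$ be as in Theorem \ref{thm:ind}, and enlarge $S$ to contain their ramified places. Let $V_i$ be the associated representations, over a common finite extension of $\Q_2$ with ring of integers $\OO$, and let $T_i\subset V_i$ be stable lattices. Fix $\theta\in X(S)$ ramified at some place $v_0$, and let $S_0$ consist of $S$ and the ramified places of $\theta$.

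Let $r$ be a large integer and put $N=r^3$. Let $K$ be the field cut out by the $T_i/2^N$ and $\mu_{2^{N+1}}$. \emph{In this section, implied constants and the word ``bounded'' refer only to the $T_i$, $S$ and $\theta$.}

\subsection{Choice of the characters}\label{sub:choice}

\begin{lem}\label{lem:probes}
There is an integer $k\geqslant1$, independent of $r$, with the following property. There are disjoint sets $Q$ and $P$ of probes outside $S_0$, with $|Q|=k$ and $|P|=2k$, such that $0$ and $\theta$ are the only classes in $H^1(G_{S_0\cup Q\cup P},\Lambda_1)$ that are trivial on $Q$ and have $\xi_P=0$.
\end{lem}

\begin{proof}
Let $K_1$ be the field cut out by $\theta$, $\mu_4$ and the $T_i/2$. Let $\Pi$ be the Galois group of its largest pro-$2$ extension unramified outside $S_0$. The group $\Pi$ is finitely generated. Its image in $\Z_2^\times\times\prod\GL(T_i)$ is a $2$-adic analytic pro-$2$ group. Such a group is finitely presented, and its closed subgroups have boundedly many generators \cite{DDMS}. So the kernel of $\Pi\to\mathrm{Gal}(K(\theta)/K_1)$ is normally generated by a bounded number $k$ of elements. Choose $Q$ with Frobenius elements close to these. Then only $0$ and $\theta$ in $H^1(G_{S_0},\Lambda_1)$ are trivial on $Q$.

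Choose $P$ by Lemma \ref{lem:twins}, with all data zero on $S_0\cup Q$, and with linking matrix block diagonal with blocks $\left(\begin{smallmatrix}s_i&1+s_i\\1+s_i&s_i\end{smallmatrix}\right)$. This matrix is its own inverse. Write a class as $y+\sum_{p\in P}\alpha_px_p$ with $y$ unramified on $P$. By \eqref{eq:frob} we have $\xi_P(y)=0$, so the condition $\xi_P=0$ forces all $x_p=0$.
\end{proof}

Put $\Sigma_0=S_0\cup Q\cup P$. Choose $r$ plain characters in succession, starting at the level $(K,\Sigma_0)$ and enlarging it each time as in Lemma \ref{lem:trans}. They generate a group $\W$ of order $2^r$, all of whose elements are neutral for $(K,\Sigma_0)$. Let $W$ be its dual group, $D_\W$ the set of its $6r$ ramified places, and $\Sigma=\Sigma_0\cup D_\W$. Then $\mathrm{Gal}(K(\W)/F)=\Gamma\times W$. For $\omega\in\W$ and $p\in D_\W$, the character $\theta\omega$ is nontrivial at $p$: either $\omega$ is ramified there, or it is trivial there and $\theta(\varphi_p)=-1$.

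A \emph{test} is a pair $(h,b)$ of an even $k\times k$ matrix and an even element over $\Z_2[G]$. Let $\omega\mapsto(h(\omega),b(\omega))$ be any function from $\W$ to the set of tests. With $e_\omega\in2^{-r}\Z[W]$ the idempotent of $\omega$, put
\[
\mathbf h=\sum_\omega e_\omega h(\omega),\qquad\mathbf u=2^{r^2}\sum_\omega e_\omega\,\diag(b(\omega),1,\dots,1).
\]
Over $\Z_2[G\times W]$, the matrix $\mathbf u$ is divisible by $4$ and $\mathbf u^*\mathbf h\mathbf u$ is twice an even matrix.

Split $P$ into $k$ pairs, and let $m\in\{0,1\}^P$. To a pair with bits $(m_1,m_2)\neq(0,0)$ attach the linear form $m_1x_1+m_2x_2$ and the number $2$. To a pair with bits $(0,0)$ attach the form $x_2$ and the number $4$. Let $J\in\GL_{2k}(\Z)$ have these forms as its last $k$ rows, and let $\beta$ be the diagonal matrix of these numbers. Then $J^{*}\diag(0,\beta)J-2\,\diag(m)$ is twice an even matrix. So Proposition \ref{prop:lift} applies at the level $(K(\W),\Sigma)$, with $d=N$ and $R=Q$, to
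\begin{equation}\label{eq:target}
H(m)=J^{*}\diag(\mathbf u^*\mathbf h\mathbf u,\beta)J,\qquad u(m)=(\mathbf u\ \ 0)J.
\end{equation}
Fix the resulting $m$, $\chi$, $D$ and $c$. The twists we use are the characters $\theta\chi\omega\in X(S)$, for $\omega\in\W$.

\subsection{Presentation matrices}

Let $U$ be the curve of $F$ with $S_0\cup D_\W\cup D$ removed, and $\overline U$ its base change to an algebraic closure of the constant field. Let $T$ be one of the $T_i$ or $T_i^\vee$, and let $n$, $V$, $\pi$ correspond to it. We have
\begin{equation}\label{eq:euler}
L(\tfrac12,\pi\otimes\theta\chi\omega)=\lambda(\omega)L_U(\omega),\qquad L_U(\omega)=\det\big(1-\Fr\mid H^1_c(\overline U,V^\vee\otimes\theta\chi\omega)\big),
\end{equation}
where $\lambda(\omega)$ is the product of the local factors on $S_0\cup D_\W$. This is Grothendieck's formula, in which the other cohomology groups vanish because $\tau_{v_0}$ acts by $-1$. The number $\lambda(\omega)$ is nonzero, does not depend on $\chi$, and has valuation $O(r)$. Indeed, a local factor on $D_\W$ is $1$, or is $2^{-n}$ times a unit.

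Put $A=\OO[W]$ and $\TT=T\otimes A\otimes\theta\chi$.

\begin{prop}\label{prop:matrix}
There are an integer $g=O(r)$ and $A$-linear maps
\[
(\Psi\ \ \partial):A^g\oplus\TT^{P\cup Q}\to A^g,\qquad\xi:A^g\oplus\TT^{P\cup Q}\to\TT^{P\cup Q},
\]
with the following properties for every $\omega\in\W$.
\begin{itemize}
\item[(i)] The kernel of $(\Psi\ \ \partial)(\omega)$ modulo $2^N$ is the module of cocycles $G_{\Sigma\cup D}\to T/2^N\otimes\theta\chi\omega$ that vanish at $\tau_{v_0}$ and are Scholz on $D$. On this module, $\xi_{P\cup Q}$ is given by $\xi(\omega)$, and $\eta_{P\cup Q}$ by the second projection.
\item[(ii)] $2^{n-n|D|}L_U(\omega)\equiv\det\Psi(\omega)\pmod{2^{N-1}}$.
\end{itemize}
\end{prop}

\begin{proof}
The complexes $R\Gamma(U,\TT)$ and $R\Gamma(\overline U,\TT)$ are perfect and commute with base change \cite{Del}. The first computes Galois cohomology with restricted ramification, which vanishes above degree $2$. Let $\mathcal C$ be the fibre of the map $R\Gamma(U,\TT)\to R\Gamma(\widehat\Z,\TT)$ defined by $1\mapsto\tau_{v_0}$. After any base change, $\mathcal C$ has cohomology only in degrees $1$ and $2$, and its $H^1$ is the module of cocycles vanishing at $\tau_{v_0}$. Its Euler characteristic is zero. As $A$ is local, $\mathcal C$ is represented by a square matrix $\Psi_0$ in degrees $1,2$.

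The complex $R\Gamma(U,\TT)$ is the fibre of $1-\Fr$ on $R\Gamma(\overline U,\TT)$, and $R\Gamma(\widehat\Z,\TT)$ is the fibre of $2$ on $\TT$. This trivializes the determinant of $\mathcal C$ in the sense of \cite{KM}. The bases in which $\Psi_0$ is written give a second trivialization. The two differ by a unit of $A$ and commute with specialization. So, up to the value at $\omega$ of a unit of $A$,
\[
\det\Psi_0(\omega)=2^n\det\big(1-\Fr\mid H^1(\overline U,V\otimes\theta\chi\omega)\big).
\]
Both sides vanish if the specialized complex is not rationally acyclic. By Poincar\'e duality, the last determinant is $L_U(\omega)\det(-\Fr\mid H^1)$. The factor $\det(-\Fr\mid H^1)$ is also the value of a unit of $A$, since $\Fr$ is an automorphism of $R\Gamma(\overline U,\TT)$.

Now reduce modulo $2^N$. By \eqref{eq:tame}, evaluation at the $\varphi_p$ gives a map from $\mathcal C$ to the complex $[\TT^D\xrightarrow{2}\TT^D]$ in degrees $1,2$. It is surjective on $H^2$ by the Poitou--Tate sequence, since $v_0\notin D$. Its fibre is therefore again represented by a square matrix $\Psi$, and its $H^1$ consists of the Scholz cocycles.

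We can take the size $g$ to be one more than the dimension of this $H^1$ over the residue field. Let $\overline T$ be the reduction of $T$ to that field. By neutrality, $g\leqslant\dim\mathcal Y_\Sigma(\overline T,1)+O(1)=O(r)$.

After adding identity blocks and changing bases, $\Psi_0\equiv\left(\begin{smallmatrix}\Psi&*\\0&2\end{smallmatrix}\right)$ modulo $2^N$. Dividing the last $n|D|$ rows by $2$ gives (ii) up to a unit of $A$, which we absorb into $\Psi$.

Finally, remove $P\cup Q$ from $U$. By the localization triangle, this extends the complex by $[\TT^{P\cup Q}\xrightarrow{0}\TT^{P\cup Q}]$ in degrees $1,2$, because Frobenius at a probe is trivial modulo $2^N$. The connecting map gives $\partial$, and restriction to the decomposition groups gives $\xi$. Lift all matrices to $A$.
\end{proof}

\subsection{Uniform bounds}

Fix $\omega$, put $\vartheta=\theta\chi\omega$, and evaluate all matrices at $\omega$. Consider
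\[
B=\begin{pmatrix}\Psi\ \ \partial\\\xi_P\end{pmatrix}:\OO^g\oplus T^{P\cup Q}\longrightarrow\OO^g\oplus T^P.
\]
The rank of the source exceeds that of the target by $nk$. If $V\simeq V^\vee$, with form $[\ ,\ ]$, we give $V^k\oplus V^k$ the form $[x,y']-[y,x']$.

\begin{lem}\label{lem:bounds}
There is a constant $e$ such that the following holds for large $r$. The elementary divisors of $B$ divide $2^e$, so $\ker B$ is free of rank $nk$. Let $X,Y$ be the matrices of $\xi_Q,\eta_Q$ in a basis of $\ker B$. Then $\binom XY$ is injective, and its elementary divisors divide $2^e$. If $V\simeq V^\vee$, its image is isotropic modulo $2^{N-e}$.
\end{lem}

\begin{proof}
Let $Z_T$ be the kernel of $B$ modulo $2^N$. We first show that a cocycle $y\in Z_T$ that is trivial on $Q$ is killed by $2^5$.

The local cohomology groups on $D_\W$ are killed by $4$, so $4y$ is trivial there. Restrict $4y$ to $K$ and apply any homomorphism $T/2^N\to\Q_2/\Z_2$. Suppose that the resulting class in $H^1(K,\Q_2/\Z_2\otimes\vartheta)$ is nonzero. A multiple of it of order $2$ then comes from a class $\psi\in H^1(K,\F_2)$ different from $0$ and $\vartheta$. Above $D_\W$ the class $\psi$ is locally $0$ or $\vartheta$, so it is Scholz where $\omega$ ramifies and unramified at the other places of $D_\W$. It inherits the conditions satisfied by $y$ on $P$, $Q$, $D$ and outside $\Sigma\cup D$. Hence $\psi\in\mathcal Y_{\Sigma_0}(\Lambda_1,\omega\chi)$, and $\psi$ is trivial on $Q$. But $\omega\chi$ is neutral for $(K,\Sigma_0)$, so by Lemma \ref{lem:probes} only $0$ and $\vartheta$ have these properties. This is a contradiction.

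We have applied three maps to $4y$: passing from a cocycle vanishing at $\tau_{v_0}$ to its class, restricting to $K$, and passing to divisible coefficients. Each has kernel killed by $2$, since $\tau_{v_0}$ acts by $-1$. So $2^5y=0$.

Let $I_T$ be the image of $Z_T$ in $(T/2^N)^{2k}$ under $(\xi_Q,\eta_Q)$. In the reciprocity law for $Z_T$ and $Z_{T^\vee}$, the places of $P\cup D$ contribute zero. By \eqref{eq:local}, the contributions of $S_0\cup D_\W$ are killed by a bounded power $2^{e_0}$. So $2^{e_0}I_T$ is orthogonal to $I_{T^\vee}$, and the sum of their lengths is at most the length of $(\OO/2^N)^{2nk}$.

On the other hand, $Z_T\simeq(\OO/2^N)^{nk}\oplus\bigoplus_j\OO/(d_j,2^N)$, where the $d_j$ are the elementary divisors of $B$, and $I_T$ surjects onto $2^5Z_T$. The same holds for $T^\vee$. Comparing lengths bounds the $d_j$. The assertions on $\binom XY$ follow from the bound $2^5$ and from the orthogonality.
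\end{proof}

Let $\mathbf n$ be the chosen basis of $\ker B$. Define $\Delta\in\OO$ by
\begin{equation}\label{eq:Delta}
\det\binom B{Z}=\Delta\det(Z\mathbf n)\qquad\text{for all }Z:\OO^g\oplus T^{P\cup Q}\to\OO^{nk}.
\end{equation}
Up to a unit, $\Delta$ is the product of the $d_j$, so it has valuation $O(r)$.

The next lemma is the only place where root numbers enter.

\begin{lem}\label{lem:parity}
If $V$ is symplectic, the valuations of the two largest invariant factors of $\ker(\Psi\bmod2^N)$ differ by $O(1)$.
\end{lem}

\begin{proof}
Here $n$ is even and $\pi$ has trivial central character. For $v\notin S$, twisting by $\vartheta$ multiplies the local root number by $\vartheta_v(-1)^{n/2}$. By the product formula, and since $\pi$ is not odd, $\varepsilon(\frac12,\pi\otimes\vartheta)=1$.

Let $\mathcal H$ be $H^1(\overline U,T\otimes\vartheta)$ modulo torsion. The Scholz condition holds for twice any cocycle, and $\tau_{v_0}$ acts by $-1$. So, by the Hochschild--Serre sequence, $\ker(\Psi\bmod2^N)$ agrees with the kernel of $1-\Fr$ on $\mathcal H/2^N$ up to kernels and cokernels of bounded exponent. It is enough to treat the latter.

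The dual lattice of $\mathcal H$ is $\mathcal H_c=H^1_c(\overline U,T^\vee\otimes\vartheta)$. A fixed embedding $T^\vee\to T$ gives a map $j:\mathcal H_c\to\mathcal H$, which is symmetric because $V$ is symplectic. The boundary exact sequence shows that $\mathcal H/((1-\Fr)\mathcal H+j\mathcal H_c)$ has bounded exponent, since the groups $H^2(F_v,T\otimes\vartheta)$ for $v\notin U$ and $H^2_c(\overline U,T\otimes\vartheta)$ do.

The kernel of $1-\Fr$ therefore lies in the span of $j\mathcal H_c$. On this span, $\Fr$ is an isometry of a nondegenerate symmetric form, and $\det(-\Fr)=\varepsilon(\frac12,\pi\otimes\vartheta)=1$. So the kernel has even rank. If it is nonzero, we are done.

Otherwise let $Z$ be the matrix of $(1-\Fr)^{-1}j$ in dual bases. The cokernel of $1-\Fr$ agrees, up to bounded exponent, with the image of $Z$ in $\mathcal H[\frac12]/\mathcal H$. Since $(1-\Fr)^{-1}+(1-\Fr^{-1})^{-1}=1$, the matrix $Z+Z^{\mathsf T}$ is integral. If the largest entry of $Z$ has absolute value $\rho>2$, then a principal $2\times2$ minor has absolute value $\rho^2$. The two largest invariant factors of the image are then equal. If $\rho\leqslant2$, they are bounded.
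\end{proof}

\subsection{Central values}

\begin{prop}\label{prop:value}
There is an integer $a\geqslant r^2$, independent of $T$ and $\omega$, such that, with $(h,b)=(h(\omega),b(\omega))$,
\[
L\left(\tfrac12,\pi\otimes\theta\chi\omega\right)=2^{na}\lambda(\omega)\Delta\cdot\big(\det(b\mid V)^2\det(hY-X)+\epsilon\big),\qquad|\epsilon|\leqslant2^{-N+O(r^2)}.
\]
If $b=2$, the invariant factors of the kernels of $\Psi$ and of $hY-X$ modulo $2^N$ have the same valuations up to $O(r^2)$.
\end{prop}

\begin{proof}
Work modulo $2^N$. Represent the classes $c_p$ by cocycles vanishing at $\tau_{v_0}$. The map $x\mapsto\sum c_px_p$ gives a matrix $\mathbf c:T^P\to\ker(\Psi\ \ \partial)$ whose local components are \eqref{eq:data}. As $\xi_P\mathbf c=1$ and $\xi_P\mathbf n=0$, the columns of $(\mathbf c\ \ \mathbf n)$ are part of a basis. Reciprocity for $c$ and the cocycles $\mathbf n$ gives $\eta_P\mathbf n=u(m)^*X$. Hence
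\[
\binom{\eta_P}{\eta_Q}(\mathbf c\ \ \mathbf n)=\begin{pmatrix}H(m)&u(m)^*X\\u(m)&Y\end{pmatrix}=:E.
\]

Since $(\Psi\ \ \partial)$ kills $\mathbf c$ and $\mathbf n$, the determinant of $(\Psi\ \ \partial)$ stacked on any $3nk$ further rows $Z$ is a constant times $\det(Z(\mathbf c\ \ \mathbf n))$. Taking $\xi_P$ as the first rows of $Z$ and using \eqref{eq:Delta}, we see that the constant is $\Delta$. Taking $Z=\eta_{P\cup Q}$ gives $\det\Psi=\Delta\det E$. The same block triangular form and Lemma \ref{lem:bounds} show that the kernels of $\Psi$ and $E$ have the same invariant factors up to bounded factors.

By \eqref{eq:target}, after the change of basis $J$ on both sides, $E$ is the direct sum of $\beta$ and
\[
\begin{pmatrix}\mathbf u^*&0\\0&1\end{pmatrix}\begin{pmatrix}h&X\\1&Y\end{pmatrix}\begin{pmatrix}\mathbf u&0\\0&1\end{pmatrix}.
\]
Thus $\det E=(\det\beta)^n\,2^{2nkr^2}\det(b\mid V)^2\det(hY-X)$. Both assertions now follow, using \eqref{eq:euler} and Proposition \ref{prop:matrix}(ii).
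\end{proof}

\section{Proofs of the theorems}\label{sec:proof}

\subsection{A finite set of tests}

Fix a degree $d_0$. Let $\mathcal K$ be the compact set of tuples $((X_i,Y_i)_{i\leqslant\ell},\Phi')$ of the following kind.
\begin{itemize}
\item Each $\binom{X_i}{Y_i}:\OO^{n_ik}\to T_i^k\oplus T_i^k$ is injective with elementary divisors dividing $2^e$. Its image is isotropic if $V_i\simeq V_i^\vee$.
\item $\Phi'\in\OO[z_1,\dots,z_\ell]$ has degree at most $d_0$ and has a unit coefficient.
\end{itemize}
For a test $(h,b)$, put $f_i=\det(b\mid V_i)^2\det(hY_i-X_i)$.

\begin{lem}\label{lem:tests}
There are a finite set $\mathcal T$ of tests and an integer $c_0$ with the following property. For every point of $\mathcal K$, some $(h,b)\in\mathcal T$ satisfies one of the two conditions below at all points of $\mathcal K$ congruent to it modulo $2^{c_0}$.
\begin{itemize}
\item[(a)] $|\Phi'(f_1,\dots,f_\ell)|\geqslant2^{-c_0}$.
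\item[(b)] $b=2$, and for some symplectic $V_i$ the matrix $hY_i-X_i$ has corank $1$ and its nonzero elementary divisors divide $2^{c_0}$.
\end{itemize}
\end{lem}

\begin{proof}
The $V_i$ are absolutely irreducible, and $V_i\not\simeq V_j,V_j^\vee$ for $i\neq j$. Apply the Jacobson density theorem to the distinct members of the list $V_i,V_i^\vee$. It shows that the even matrices $h$ span a product of subspaces of the $\mathrm{End}(V_i^k)$: the whole space if $V_i\not\simeq V_i^\vee$, and the self-adjoint endomorphisms otherwise. They form an additive group, so they are Zariski dense in this product. The same holds for $b$.

Fix a point of $\mathcal K$. The kernel of $hY_i-X_i$ is the intersection of the span of $\binom{X_i}{Y_i}$ with the graph $\{(hy,y)\}$. If $V_i\not\simeq V_i^\vee$, these graphs are dense in the Grassmannian. If $V_i$ is orthogonal, they are dense in the Lagrangian Grassmannian of a symplectic space. In both cases the intersection is zero for generic $h$. If $V_i$ is symplectic, the graphs are dense in one of the two families of maximal isotropic subspaces of a quadratic space. The dimension of the intersection is then generically $0$ or $1$, and its parity is independent of $h$ and locally constant on $\mathcal K$.

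If this parity is odd for some $i$, then some test satisfies (b) near the point, for a suitable $c_0$. Otherwise choose $h$ with all $\det(hY_i-X_i)\neq0$. As $b$ varies, $(f_1,\dots,f_\ell)$ runs through a Zariski dense set, so some test satisfies (a) near the point. We conclude by compactness.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ind}}

Suppose that a nonzero polynomial $\Phi$ vanishes at all the points in question. We may choose $\OO$ at the start of Section \ref{sec:det} so that, after scaling, $\Phi$ has coefficients in $\OO$. Give $z_i$ the weight $n_i$, and let $\Phi_0$ be the nonzero homogeneous part of $\Phi$ of lowest weight. Apply Lemma \ref{lem:tests} with $d_0=\deg\Phi$. The set $\mathcal T$ and the integer $c_0$ do not depend on $r$. Implied constants may now depend on $\Phi$.

Take $r$ large, and fix $Q$, $P$ and $\W$. For each function $\mathbf t:\W\to\mathcal T$, Section \ref{sec:det} produces a character $\chi$ and matrices $\Psi_i,\partial_i,\xi_i$ over $A$. For each $\omega$ these give $X_i$, $Y_i$ and $\Delta_i$.

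We attach to them a point of $\mathcal K$. For self-dual $V_i$, change $(X_i,Y_i)$ by a multiple of $2^{N-O(1)}$ to make the image exactly isotropic. This is possible by Lemma \ref{lem:bounds} and Hensel's lemma, since the equations of isotropy define a submersion at injective matrices, uniformly on compact sets. Take for $\Phi'$ the polynomial
\[
\Phi_0\big(\lambda_1(\omega)\Delta_1z_1,\dots,\lambda_\ell(\omega)\Delta_\ell z_\ell\big),
\]
divided by a power of a uniformizer so as to be integral with a unit coefficient.

\emph{Neither (a) nor (b) holds at this point for the test $\mathbf t(\omega)$.} Indeed, insert Proposition \ref{prop:value} into the relation $\Phi=0$ for the character $\theta\chi\omega$. The $\lambda_i\Delta_i$ have valuation $O(r)$, while the parts of higher weight carry an extra factor $2^a$. So
\[
|\Phi'(f_1,\dots,f_\ell)|\leqslant2^{-r^2+O(r)},
\]
which excludes (a). If (b) held, Proposition \ref{prop:value} would show that $\ker(\Psi_i(\omega)\bmod2^N)$ has one invariant factor of valuation $r^3-O(r^2)$ and all others of valuation $O(r^2)$. This contradicts Lemma \ref{lem:parity}. The argument applies for any choice of the bases $\mathbf n$.

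We now count. Let $\mathfrak a\subset A$ be the ideal generated by $2$ and the augmentation ideal, and put $c_1=c_0+e+1$. Call the matrices $\Psi_i,\partial_i,\xi_i$ modulo $\mathfrak a^{c_1}$, for $i\leqslant\ell$, the \emph{record} of $\mathbf t$. They have $O(r^2)$ entries. The ring $A/\mathfrak a^{c_1}$ is spanned over $\OO/2^{c_1}$ by the monomials of degree less than $c_1$ in $r$ elements. So the number of records is at most $2^{O(r^{c_1+2})}$.

Suppose that two functions have the same record. Since $\omega(\mathfrak a)\subset2\OO$, their matrices at $\omega$ are congruent modulo $2^{c_1}$. By Lemma \ref{lem:bounds}, their matrices $B$ satisfy $B'=B\gamma$ with $\gamma\equiv1$ modulo $2^{c_0+1}$. We may take $\mathbf n'=\gamma^{-1}\mathbf n$, and then $\Delta'=\Delta\det\gamma$. So their points of $\mathcal K$ are congruent modulo $2^{c_0}$.

For each record $\rho$, fix one function with that record. Let $\mathbf t_\rho(\omega)$ be a test that Lemma \ref{lem:tests} assigns to its point at $\omega$. The preceding paragraphs show that every function $\mathbf t$ with record $\rho$ satisfies $\mathbf t(\omega)\neq\mathbf t_\rho(\omega)$ for all $\omega\in\W$. Counting all functions $\mathbf t$, we obtain
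\[
|\mathcal T|^{2^r}\leqslant2^{O(r^{c_1+2})}\,(|\mathcal T|-1)^{2^r}.
\]
This is false for large $r$. \qed

\subsection{Proof of Theorem \ref{thm:nv}}

By the functional equation, $L(\frac12,\pi\otimes\chi)$ and $L(\frac12,\widetilde\pi\otimes\chi)$ vanish together. We may therefore discard repetitions and contragredients from the list, and apply Theorem \ref{thm:ind}. A Zariski dense subset of $\C^\ell$ has infinitely many points outside the coordinate hyperplanes. \qed

\subsection{Proof of Theorem \ref{thm:det}}

By Theorem \ref{thm:nv}, there is a $\chi_1\in X(S)$ that satisfies \eqref{eq:prop} and has $L(\frac12,\pi\otimes\chi_1)\neq0$. Then $\pi\otimes\chi_1$ and $\pi'\otimes\chi_1$ both have nonzero central value, so neither is odd. All but finitely many of the pairs of central values of their twists by $X(S)$ lie on the line $z_1=\kappa z_2$. By Theorem \ref{thm:ind}, the two representations are isomorphic or contragredient. Twisting back by $\chi_1$ gives $\pi'\simeq\pi$ or $\pi'\simeq\widetilde\pi$. \qed

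\end{document}
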